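\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{setting}[theorem]{Setting}
\numberwithin{equation}{section}

\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Gm{\mathbb{G}_m}
\newcommand\OO{\mathcal{O}}
\newcommand\fm{\mathfrak{m}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Boundedness of K-semistable Fano varieties]{Boundedness of K-semistable Fano varieties in positive characteristic}
\author{Claude}
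\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every positive characteristic, K-semistable Fano varieties of fixed dimension and with volume bounded from below form a bounded family. This follows from a boundedness theorem for polarised klt pairs.
\end{abstract}

\maketitle

\section{Introduction}

The Minimal Model Program (MMP) aims to decompose varieties into Fano, Calabi--Yau, and canonically polarised pieces. To classify these pieces, one first needs to know when they fit into finitely many families. For Fano varieties in characteristic zero this is well understood. Smooth ones are bounded in each dimension by \cite{KMM}, and so are $\epsilon$-lc ones by Birkar's solution of the Borisov--Alexeev--Borisov (BAB) conjecture (\cite{Bir19,Bir21}). Jiang \cite{Jia20} showed that K-semistable Fano varieties with volume bounded from below are bounded, which is the first step in the construction of their moduli spaces (see \cite{LLX,XZ} for other proofs).

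The arguments for singular varieties rely on vanishing theorems, and much less is known in characteristic $p>0$. Surfaces were treated by Alexeev \cite{Ale}. In dimension three, the MMP holds for $p>5$ by the work started in \cite{HX}, and Hacon and Witaszek \cite{HW} extended it to $p=5$ by lifting bounded complements with the help of Frobenius. Boundedness of threefolds of Fano type in large characteristic is the subject of \cite{Jia26}. A basic difficulty, which is at the centre of \cite{HW}, is that klt singularities need not be F-regular, and klt Fano varieties need not be globally F-split (\cite{CTW}). In such cases the sections supplied by the trace of Frobenius may all have a common zero.

In this article we prove Jiang's theorem in all dimensions and all positive characteristics. All ground fields are algebraically closed. A set of varieties is \emph{bounded} if its members are geometric fibres of one projective morphism of schemes of finite type over $\mathbb{F}_p$.

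\begin{theorem}\label{thm:kss}
Fix a prime $p$, a positive integer $n$, and a real number $V>0$. The K-semistable klt Fano varieties $X$ of dimension $n$ and characteristic $p$ with $(-K_X)^n\geq V$ form a bounded family.
\end{theorem}

Here K-semistability is understood in the valuative sense of \cite{Fuj19}, recalled in Section \ref{sec:end}. It is used only to bound the $\alpha$-invariant. For an ample $\Q$-divisor $L$ on a projective klt pair $(X,\Delta)$, this invariant is
\[
\alpha(X,\Delta;L):=\inf\{\operatorname{lct}(X,\Delta;D)\mid 0\leq D\sim_{\Q}L\},
\]
where the thresholds are defined by all prime divisors over $X$. Our main result applies to arbitrary polarisations, which are not assumed to be Cartier.

\begin{theorem}\label{thm:main}
Fix a prime $p$ and positive integers $n$ and $a$. There is a positive integer $m$ with the following property. Let $(X,\Delta)$ be an $n$-dimensional projective klt pair of characteristic $p$, and let $L$ be an ample $\Q$-Cartier Weil divisor such that
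\[
L^n\geq \tfrac1a,\qquad \alpha(X,\Delta;L)\geq \tfrac1a,\qquad\text{and}\qquad aL-(K_X+\Delta)\text{ is big}.
\]
Then $mL$ is Cartier and very ample, and $L^n\leq (na)^n$. In particular, such varieties $X$ are bounded. If the non-zero coefficients of $\Delta$ are at least $\frac1a$, then the pairs $(X,\Supp\Delta)$ are bounded as well.
\end{theorem}

\begin{corollary}[Log Fano pairs]\label{cor:fano}
Fix $p$, $n$, and $a$. The $n$-dimensional projective klt pairs $(X,\Delta)$ of characteristic $p$ such that $a\Delta$ is integral and $-(K_X+\Delta)$ is ample, with volume and $\alpha$-invariant at least $\frac1a$, are bounded. Their Cartier indices and volumes take finitely many values, and they admit klt $N$-complements for some $N=N(p,n,a)$.
\end{corollary}

We make no assumptions on F-singularities, and we use neither the MMP nor resolution of singularities (for recent announcements on the latter, see \cite{JS}). We do not prove the BAB conjecture in characteristic $p$. Corollary \ref{cor:fano} reduces it to lower bounds for the volume and the $\alpha$-invariant of $\epsilon$-lc Fano varieties. Our constant $m$ is not effective.

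\subsection{The idea of the proof of Theorem \ref{thm:main}}

It is not hard to see that a bounded multiple of $L$ defines a birational map (Section \ref{sec:bir}). The problem is to remove the base points. Frobenius traces cannot do this, so we use them only to obtain estimates with a bounded error. The sections themselves come from Keel's theorem.

Take a sequence $(X_j,\Delta_j,L_j)$ as in Theorem \ref{thm:main}. The proof has three steps.
\begin{enumerate}
\item We construct alterations $\pi_j\colon Y_j\to X_j$ such that $(Y_j,\pi_j^*L_j)$ belong to a bounded family.
\item We show that the induced maps to the punctured cones over $X_j$ have fibres of bounded degree.
\item We deduce that the divisor $\pi_j^*L_j$ extends to a semiample divisor on the generic member of the family.
\end{enumerate}
Given (3), a bounded multiple of $\pi_j^*L_j$ is free, and we conclude by taking norms.

For Step (1), we express the order of $L_j$ along any divisor over $X_j$ in terms of a bounded list of Wronskians (Proposition \ref{prop:wronskian}). To this end, we degenerate a fat point of the cone along an arc, and show that the limiting ideal forces a relation between sections of different bounded degrees. Step (2) rests on an Izumi inequality whose constant does not depend on $j$ (Lemma \ref{lem:izumi}). Step (3) is an induction on closed subsets, which combines Keel's theorem \cite{Kee99} with Koll\'ar's quotients by finite equivalence relations \cite{Kol}.

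In the first two steps we encounter filtrations which are compatible with Cartier operators. Lemma \ref{lem:valuation} turns such a filtration into a valuation of bounded log discrepancy, to which the bound on the $\alpha$-invariant can be applied. This is our replacement for F-regularity.

Several ingredients have precedents. Log discrepancies of real valuations were defined through Cartier operators by Canton \cite{Can}; see also Temkin's K\"ahler seminorm \cite{Tem}. Section \ref{sec:bir} is close in spirit to \cite{MS,Mus}. Degenerations of fat points were used to bound normalised volumes by Liu and Xu \cite{LX}. The sum of two filtrations in Lemma \ref{lem:izumi} is that of Xu and Zhuang \cite{XZ}, and uniform Izumi inequalities in characteristic zero appear in \cite{Zhu}. The link between bounded equivalence relations and semiampleness is due to Keel \cite{Kee03}, and we use ultraproducts as in \cite{dFM}.

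\section{Preliminaries}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and $q=p^e$ with $e\geq1$. A \emph{pair} $(X,\Delta)$ consists of a normal variety and an effective $\Q$-divisor such that $K_X+\Delta$ is $\Q$-Cartier. For a Weil divisor $D$, we regard $H^0(D)$ as a subspace of the function field. A \emph{klt $N$-complement} of $(X,\Delta)$ is a klt pair $(X,\Delta^c)$ with $\Delta^c\geq\Delta$ and $N(K_X+\Delta^c)\sim0$.

Valuations are real-valued and trivial on $k$. If $X$ is projective and $D$ is $\Q$-Cartier, then $v(D)$ is defined by a local equation at the centre of $v$. For a free Cartier divisor $D$, the number $-v(D)$ is the minimum of $v$ on a basis of $H^0(D)$. Hence $v\mapsto v(D)$ is always continuous for the topology of pointwise convergence.

If $\fm$ is the maximal ideal of a regular local ring of dimension $d$, then
\begin{equation}\label{eq:pigeon}
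\fm^i\subseteq(\fm^{i'})^{[q]}\qquad\text{for } i'=\max\big(0,\lceil (i-d(q-1))/q\rceil\big).
\end{equation}

\subsection{Log discrepancies}

Let $K/k$ be a function field of dimension $n$, and let $\Tr$ be the Cartier operator on $\Omega^n_K$. A non-zero form $\omega\in\Omega_K^n$ defines a $p^{-1}$-linear map $\phi_\omega(f):=\Tr(f\omega)/\omega$. For a non-zero $q^{-1}$-linear map $\psi\colon K\to K$ and a valuation $v$, set
\[
A_\psi(v):=\sup_{\psi(f)\neq0}\frac{v(f)-q\,v(\psi(f))}{q-1}\in\R\cup\{\infty\},\qquad A_\omega:=A_{\phi_\omega}.
\]
The numerator does not change when $f$ is multiplied by a $q$-th power, so we may prescribe $\psi(f)$ when computing the supremum. It follows that $A_{\phi_\omega^e}=A_\omega$. Therefore, for $\theta\in K^\times$,
\begin{equation}\label{eq:twist}
A_{\theta\omega}(v)=A_\omega(v)+v(\theta),\qquad A_{\phi_\omega^e(\theta\,\cdot\,)}(v)=A_\omega(v)-\frac{v(\theta)}{q-1}.
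\end{equation}

Let $t_1,\dots,t_n$ be a $p$-basis of $K$, that is, a separating transcendence basis, and let $\eta=\dlog t_1\wedge\dots\wedge\dlog t_n$. Every $f\in K$ satisfies
\begin{equation}\label{eq:expansion}
f=\sum_{b\in[0,q)^n}t^bf_b^q,\qquad\text{where } f_b=\phi_\eta^e(t^{-b}f),
\end{equation}
and so
\begin{equation}\label{eq:orthogonal}
v(f)-(q-1)A_\eta(v)\leq\min_b v(t^bf_b^q)\leq v(f).
\end{equation}
Note that $A_\eta\geq0$, as $\phi_\eta(1)=1$. If $E$ is a prime divisor, $t_1$ is a uniformiser, and $t_2,\dots,t_n$ lift a $p$-basis of $k(E)$, then $A_\eta(\ord_E)=0$. Thus $A_\omega(\ord_E)=1+\ord_E\omega$ for every $\omega$. Consequently, for a projective pair $(X,\Delta)$ with $K_X=\Div\omega$, the function
\[
A_{X,\Delta}(v):=A_\omega(v)-v(K_X+\Delta)
\]
extends the usual log discrepancy to all valuations.

The \emph{Taylor homomorphism} $\tau\colon K\to K[[z_1,\dots,z_n]]$ is the $k$-algebra map which is the identity modulo $(z)$ and sends $t_i$ to $t_i(1+z_i)$. We write $\tau(f)=\sum_\beta D_\beta(f)z^\beta$. If $q>\max_i\beta_i$, then
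\begin{equation}\label{eq:hasse}
D_\beta(f)=\sum_b\binom{b}{\beta}t^bf_b^q.
\end{equation}

The next lemma lets us pass from divisors to arbitrary valuations without a log resolution.

\begin{lemma}\label{lem:density}
Suppose that $A_\omega(v)<\infty$. For every finite set $S\subseteq K^\times$ and every $\epsilon>0$, there is a divisorial or trivial valuation $v'$ such that $|v'-v|<\epsilon$ on $S$ and $A_\omega(v')<A_\omega(v)+\epsilon$.
\end{lemma}

\begin{proof}
Fix $\delta>0$. We first find a $p$-basis with $A_\eta(v)\leq n\delta$. Choose a chain $K^p=K_0\subset\dots\subset K_n=K$ of extensions of degree $p$, and derivations $\partial_i$ of $K_i$ with kernel $K_{i-1}$. By \eqref{eq:orthogonal}, a $K^p$-linear map lowers $v$ by a bounded amount. So we can pick $t_i\in K_i$ at which $v(\partial_it)-v(t)$ is within $\delta$ of its infimum. Rescale $\partial_i$ so that $\partial_it_i=t_i$. Then $\partial_i$ lowers $v$ by at most $\delta$, and $1-\partial_i^{p-1}$ is the projection of $K_i=\bigoplus_{b<p}K_{i-1}t_i^b$ onto $K_{i-1}$. The composite of these projections is $f\mapsto\phi_\eta(f)^p$. Hence $A_\eta(v)\leq n\delta$.

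Fix a rational number $\rho$ with $pn\delta<\rho<2pn\delta$, and add $\omega/\eta$ to $S$. By \eqref{eq:twist}, and since $\delta$ is arbitrary, it is enough to find $v'$ arbitrarily close to $v$ on $S$ with $A_\eta(v')\leq n\rho$.

For a valuation $w$, let $\mathcal T_w$ be the ring of series $\sum c_\beta z^\beta$ over the completion of $(K,w)$ such that $w(c_\beta)+\rho|\beta|\to\infty$. It is complete for the Gauss valuation $w_\rho:=\min_\beta(w(c_\beta)+\rho|\beta|)$. For $\beta\neq0$ we may take $q\leq p|\beta|$ in \eqref{eq:hasse}, so \eqref{eq:orthogonal} gives $v(D_\beta f)\geq v(f)-pn\delta|\beta|$. Thus $\tau(K)\subseteq\mathcal T_v$, and $v_\rho(\tau(f)-f)>v(f)$ for $f\neq0$.

Write $K=k(t)(y)$, where $\Phi(t,y)=0$ for a polynomial $\Phi$ with $\Phi_y(t,y)\neq0$. Let $S'\subseteq k[t,y]$ consist of $\Phi_y(t,y)$ and of numerators and denominators of the elements of $S$. Let $y_M$ be the truncation of $\tau(y)$ in degree $M$. For $M\gg0$, the value $v_\rho(\Phi(t(1+z),y_M))$ is as large as we wish, and
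\[
v_\rho\big(g(t(1+z),y_M)-g\big)>v(g)\qquad\text{for } g\in S'.
\]
For fixed $M$, these are strict inequalities between the values of finitely many elements of $K$. Hence they hold for every $w$ close to $v$. Moreover, $w_\rho(y_M)$ is then bounded below independently of $M$. Newton's method gives a root of $\Phi(t(1+z),\,\cdot\,)$ in $\mathcal T_w$ which is as close to $y_M$ as we wish and has constant term $y$. By uniqueness, this root is $\tau(y)$. Therefore $v':=w_\rho\circ\tau$ is a valuation on $k[t,y]$, and its extension to $K$ agrees with $w$ on $S$. Divisorial valuations with rational values are dense (\cite{BoJ}), so we may take $w$ to be one of them. Then $v'$ is discrete or trivial.

The series $\tau(D_\beta g)$ is $(1+z)^\beta$ times the $\beta$-th Hasse derivative of $\tau(g)$. Thus $v'(D_\beta g)\geq v'(g)-\rho|\beta|$ for $g\in k[t,y]$. By \eqref{eq:hasse},
\[
\phi_\eta(g)^p=\sum_{\beta\in[0,p)^n}(-1)^{|\beta|}D_\beta(g).
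\]
Denominators can be cleared by $p$-th powers, so $A_\eta(v')\leq n\rho$.

Finally, suppose that $v'$ is non-trivial, with valuation ring $\OO$ and residue field $\kappa$. By \eqref{eq:orthogonal}, $\OO$ is a finite $\OO^p$-module, necessarily free of rank $p^n$. Hence $[\kappa:\kappa^p]=p^{n-1}$. This forces $\kappa$ to have transcendence degree $n-1$, and so $v'$ is divisorial.
\end{proof}

\begin{corollary}\label{cor:alpha}
If $\alpha(X,\Delta;L)\geq\frac1a$ and $0\leq D\sim_\Q mL$ with $m>0$, then $v(D)\leq am\,A_{X,\Delta}(v)$ for every valuation $v$.
\end{corollary}

\begin{proof}
This holds for divisorial and trivial valuations. Apply Lemma \ref{lem:density} and the continuity of $v(D)$ and $v(K_X+\Delta)$.
\end{proof}

\subsection{Compatible filtrations}

Let $R$ be a domain essentially of finite type over $k$. Let $\Psi$ be a non-empty set of non-zero maps $\psi\colon R\to R$, each of which is $q^{-1}$-linear for some $q$ depending on $\psi$. A \emph{filtration} is a function $F\colon R\to[0,\infty]$ with $F(0)=\infty$,
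\[
F(f+g)\geq\min(F(f),F(g)),\qquad\text{and}\qquad F(fg)\geq F(f)+F(g).
\]
We say that $F$ has \emph{level} $b\geq0$ if $qF(\psi(f))\geq F(f)-(q-1)b$ for all $f\in R$ and $\psi\in\Psi$.

\begin{lemma}\label{lem:valuation}
Let $F$ be a filtration of level $b$ such that $\sup_mF(c^m)/m<\infty$ for all non-zero $c\in R$. Then there is a valuation $u$ of the fraction field of $R$ such that $u\geq F$ on $R$ and $A_\psi(u)\leq b$ for all $\psi\in\Psi$.
\end{lemma}

\begin{proof}
Fix a $q_0^{-1}$-linear map $\psi_0\in\Psi$. Choose $c\neq0$ such that $R[1/c]$ is regular and $\psi_0$ generates its module of $q_0^{-1}$-linear maps. Regular rings are strongly F-regular, so for every non-zero $g\in R$ there is a finite expression
\begin{equation}\label{eq:test}
c^N=\sum_i\psi_0^{e_i}(gr_i),\qquad r_i\in R.
\end{equation}
Set $\mu:=\sup_mF(c^m)/m$. Let $\mathcal S$ be the set of filtrations $G\geq F$ of level $b$ with $G(c^m)\leq m\mu$ for all $m\geq0$. By Zorn's lemma, it has a maximal element $G$. By \eqref{eq:test}, $G$ is finite on non-zero elements. We will show that $G$ is a valuation.

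First, we prove that $G(f^m)=mG(f)$, by imitating the conductor argument which extends Cartier operators to normalisations. Let $G^\sharp(f)$ be the supremum of those $\lambda$ for which there is $g\neq0$ such that $G(gf^m)-m\lambda$ is bounded below for $m\geq0$. Then $G^\sharp$ is a filtration, and $G^\sharp(f)\geq G(f^m)/m$ for all $m\geq1$. By maximality, it suffices to check that $G^\sharp\in\mathcal S$.

Take $f,g,\lambda$ as above. Multiplying \eqref{eq:test} by $f^m$, we see that $G(c^Nf^m)-m\lambda$ is bounded below. For $f=c^i$ this gives $\lambda\leq i\mu$, so $G^\sharp(c^i)\leq i\mu$. To compute the level, set
\[
H(h):=\inf_{m\geq0}\big(G(hf^m)-m\lambda\big).
\]
Then $H\leq G$, $H(hh')\geq H(h)+G(h')$, and $H(hf)\geq H(h)+\lambda$. Hence $H(h^qf)\geq qH(h)+\lambda$. Since $\psi(h)f^m=\psi(hf^{qm})$, we also have $qH(\psi(h))\geq H(h)-(q-1)b$. Therefore
\[
H(h\psi(f))=H(\psi(h^qf))\geq H(h)+\frac{\lambda-(q-1)b}{q}.
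\]
Iterating this from $h=g$ gives $qG^\sharp(\psi(f))\geq\lambda-(q-1)b$, as required.

Now, for $g\neq0$, set $G_g(f):=\sup_m\big(G(fg^m)-mG(g)\big)$. The sequence is non-decreasing, so $G_g\geq G$ is a filtration. It has level $b$, because $\psi(f)g^m=\psi(fg^{qm})$. We have $G_c(c^i)=iG(c)$, so $G_c\in\mathcal S$ and $G_c=G$. That is, $G(fc)=G(f)+G(c)$ for all $f$. This implies that $G_g(c^i)=iG(c)$ for every $g$. Hence $G_g=G$, and $G(fg)=G(f)+G(g)$.

Let $u$ be the extension of $G$ to the fraction field. Clearing denominators by $q$-th powers, we obtain $A_\psi(u)\leq b$.
\end{proof}

\subsection{Cones}\label{ss:cones}

Let $(X,\Delta)$ be a projective pair with function field $K$ and $K_X=\Div\omega$, and let $N$ be a $\Q$-Cartier Weil divisor. Let $U\subseteq X$ be an affine open subset on which positive multiples of $N$ and $K_X+\Delta$ are principal. The ring
\[
T:=\bigoplus_{m\in\Z}H^0(U,mN)\,t^m\subseteq K(t)
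\]
is a finitely generated normal domain. Set $\eta:=\omega\wedge\dlog t$, and let $\Psi$ be the set of maps $\phi_\eta^e(\theta\,\cdot\,)$, where $\theta\in K^\times$ satisfies $\Div\theta\geq(q-1)(K_X+\Delta)$ on $U$.

\begin{lemma}\label{lem:cone}
Every $\psi\in\Psi$ preserves $T$. Let $u$ be a valuation of $K(t)$ which is non-negative on $T$, and let $v:=u|_K$. Then $u(ft^m)=v(\Div f+mN)$ for $f\in K^\times$, and
\[
\sup_{\psi\in\Psi}A_\psi(u)=A_\eta(u)-v(K_X+\Delta)\geq A_{X,\Delta}(v).
\]
\end{lemma}

\begin{proof}
The element $\phi_\eta^e(ft^m)$ equals $\phi_\omega^e(f)t^{m/q}$ if $q$ divides $m$, and is zero otherwise. In particular, $A_\eta(u)\geq A_\omega(v)$. For every Weil divisor $D$ we have
\begin{equation}\label{eq:trace}
\phi_\omega^e\big(\OO_X(K_X+qD)\big)\subseteq\OO_X(K_X+D),
\end{equation}
and the first assertion is the case $D=mN-K_X$. If $iN=\Div g$ on $U$, then $g^{-1}t^i$ is a unit of $T$, so $u(t)=v(N)$.

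By \eqref{eq:twist}, it remains to see that the infimum of $v(\theta)/(q-1)$ is $v(K_X+\Delta)$. Write $i(K_X+\Delta)=\Div g$ on $U$, and take $\theta=g^{\lfloor(q-1)/i\rfloor}g_0$ with $q\to\infty$. Here $g_0$ is a fixed function with $\Div g_0\geq i'(K_X+\Delta)$ on $U$ for $0\leq i'<i$.
\end{proof}

\subsection{Ultraproducts}\label{ss:ultra}

Fix a non-principal ultrafilter on $\mathbb N$. The phrase \emph{almost all $j$} refers to it. Let $k$ be the ultraproduct of algebraically closed fields $k_j$ of characteristic $p$; it is algebraically closed. Any finite collection of $k$-schemes of finite type, morphisms, sheaves, and sections is defined over a finitely generated subring $B\subseteq k$. Representatives of the generators of $B$ give homomorphisms $B\to k_j$ for almost all $j$. We denote the resulting base change by a subscript $j$.

Each non-zero element of $B$ has non-zero image in almost all $k_j$. Hence a constructible property (see \cite[\S9]{EGA}) holds over $k$ if and only if it holds for almost all $j$. Similarly, dimensions, intersection numbers, and orders of vanishing are preserved. For a $k$-scheme $V$ of finite type, $V(k)$ is the ultraproduct of the sets $V_j(k_j)$.

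The \emph{degree} of a closed subset of projective space is the sum of the degrees of its irreducible components. A closed subset of degree at most $b$ is cut out by forms of degree $b$. Thus any sequence of closed subsets of $\mathbb P^N_{k_j}$ of bounded degree comes from a closed subset of $\mathbb P^N_k$.

\section{Effective birationality}\label{sec:bir}

In this section and the next we work in the following setting.

\begin{setting}\label{setting}
Let $(X,\Delta)$ and $L$ be as in Theorem \ref{thm:main}, and let $K:=k(X)$. The positive integers $m_0,m_1,m_2,c_1$ introduced below depend only on $n$ and $a$.
\end{setting}

The blow-up of a smooth point $x\in X$ has log discrepancy at most $n$. So
\begin{equation}\label{eq:mult}
\operatorname{mult}_xD\leq na\qquad\text{for } 0\leq D\sim_\Q L.
\end{equation}
Hence $h^0(mL)\leq\binom{nam+n}{n}$ and $L^n\leq(na)^n$.

\begin{lemma}\label{lem:pbasis}
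There is $m_1$ such that, for all $m\geq m_1$, we have $H^0(mL-K_X)\neq0$, and $H^0(mL)$ contains elements $s_0,\dots,s_n$ whose ratios $s_i/s_0$ form a $p$-basis of $K$.
\end{lemma}

\begin{proof}
We will find $m_0$ such that $H^0(K_X+N)$ contains such elements for every Weil divisor $N\sim_\Q m_0L+E$ with $E\geq0$. The lemma then follows with $m_1=m_0+2a$, by taking $N=mL-K_X$ and $N=mL-2K_X$.

Choose a smooth point $x$ outside the supports of $N$, $L$, $E$, and $K_X=\Div\omega$, with local parameters $z_1,\dots,z_n$. Let $\nu(f)\in\Z^n$ be the exponent of the lowest term of $f$ in the graded lexicographic order. The Okounkov body $\Omega$ of $L$ has volume $L^n/n!\geq1/(a\cdot n!)$ (\cite{LM,KK}), and lies in $[0,na]^n$ by \eqref{eq:mult}. So it contains a ball whose radius depends only on $n$ and $a$. We can therefore choose $m_0$ such that the interior of $m_0\Omega$ contains lattice points $u_0$ and $u_i=u_0+e_i$ for $1\leq i\leq n$.

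Since $N$ is big, the semigroup $\{(\nu(f),l)\mid 0\neq f\in H^0(lN)\}$ generates the group $\Z^{n+1}$. Its closed cone contains $m_0\Omega\times\{1\}$. By \cite[Theorem 1.6]{KK}, the semigroup contains all but finitely many lattice points of any closed subcone of the interior. Multiplying by a fixed non-zero section of some $K_X+l_0N$, we find for $q\gg0$ sections $f_i\in H^0(K_X+qN)$ with $\nu(f_i)=qu_i-\mathbf 1$, where $\mathbf 1=(1,\dots,1)$.

The operator $\Tr^e$ sends $z^{qu-\mathbf 1}dz$ to $z^{u-\mathbf 1}dz$ and kills all other monomial forms. Thus $s_i:=\phi_\omega^e(f_i)\in H^0(K_X+N)$ has $\nu(s_i)=u_i-\mathbf 1$. We get $\nu(s_i/s_0)=e_i$, so these ratios are $p$-independent.
\end{proof}

From now on, fix such $s_0,\dots,s_n\in H^0(m_1L)$, and set
\[
x_i:=\frac{s_i}{s_0},\qquad\omega:=\dlog x_1\wedge\dots\wedge\dlog x_n,\qquad\Theta:=\sum_{i=0}^n(\Div s_i+m_1L).
\]
We take $K_X=\Div\omega$. As $\omega$ has at most simple poles, $K_X+\Theta\geq0$.

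\begin{proposition}\label{prop:sections}
There are $m_2$ and $c_1$ such that the following hold.
\begin{enumerate}
\item For every valuation $v$ and every $m>m_2$, there is $D\in|mL|$ with $v(D)\leq c_1A_{X,\Delta}(v)$.
\item The linear system $|mL|$ is birational for $m>m_1+m_2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Set $m_2:=(n+2)m_1$ and $c:=gs_0\cdots s_n$, where $0\neq g\in H^0(m_1L-K_X)$. Then $\Div c+m_2L\geq K_X+\Theta\geq0$. Let $m\geq1$ and $0\neq f\in H^0(qmL)$, and expand $f=\sum x^bf_b^q$ as in \eqref{eq:expansion}. We have
\[
x^{-b}f\in H^0\big(qmL+(q-1)\Theta\big)\subseteq H^0\big(K_X+q(mL+\Theta)\big).
\]
So \eqref{eq:trace} gives $cf_b\in H^0((m+m_2)L)$.

For some $b$ we have $v(x^bf_b^q)\leq v(f)$. For this $b$, the divisor $D=\Div(cf_b)+(m+m_2)L$ satisfies
\[
v(D)\leq\tfrac1q\,v(\Div f+qmL)+v(\Div c+m_2L)+\sum_i|v(x_i)|.
\]
By Corollary \ref{cor:alpha}, the last two terms add up to at most $a(m_2+nm_1)A_{X,\Delta}(v)$. Since a multiple of $L$ is free, we can choose $f$ so that $v(\Div f+qmL)$ stays bounded as $q\to\infty$. The minimum of $v$ on $|(m+m_2)L|$ is attained, so (1) follows.

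For $q\gg0$, the ratios of elements of $H^0(qmL)$ generate $K$. As $c^qf=\sum x^b(cf_b)^q$, the field $K$ is also generated by the $x_i$ and the ratios of elements of $H^0((m+m_2)L)$. This implies (2).
\end{proof}

\section{Wronskians}

We now determine the orders of $L$ along all divisors over $X$, up to a finite ambiguity. Set
\[
l:=c_1(n+1)+1\qquad\text{and}\qquad N:=\binom{l+n}{n+1}.
\]
Thus $N$ is the number of $\beta\in\Z_{\geq0}^{n+1}$ with $|\beta|<l$. Let $D_\beta$ be the Taylor coefficients on $K(t)$ for the $p$-basis $x_1,\dots,x_n,t$. Choose a basis of $H^0(mL)$ for each of the $N+1$ integers $m$ with $m_2<m\leq m_2+N+1$. Consider the matrix
\[
\mathcal W:=\big(t^{-m}D_\beta(ft^m)\big),
\]
whose rows are indexed by the $\beta$ with $|\beta|<l$, and whose columns are indexed by the basis elements $f\in H^0(mL)$. Its entries lie in $K$.

\begin{proposition}\label{prop:wronskian}
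For every prime divisor $E$ over $X$, there are non-zero minors $w,w'$ of $\mathcal W$ and an integer $1\leq d\leq N$ such that
\[
d\cdot\ord_E(L)=\ord_E(w/w').
\]
\end{proposition}

\begin{proof}
Take an arc which meets $E$ transversally at a general point and is otherwise general. Reparametrise it by $\sigma\mapsto\sigma^{i_0}$, where $i_0L$ is Cartier. Let $T$ and $\Psi$ be as in Subsection \ref{ss:cones}, for the divisor $L$ and a neighbourhood $U$ of the origin of the arc in $X$. Sending $t$ to $\sigma^{i_0\ord_E(L)}$, we obtain a homomorphism $\gamma\colon T\to k[[\sigma]]$. For every non-zero minor $w$ and every $m\in\Z$,
\begin{equation}\label{eq:arc}
\ord_\sigma\gamma(wt^{m})=i_0\big(\ord_E(w)+m\ord_E(L)\big).
\end{equation}
The generic point of $\gamma$ is a rational point $y$ of $\Spec(T\otimes k((\sigma)))$. Near $y$, the functions $x_1,\dots,x_n,t$ are invertible \'etale coordinates.

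We first construct a valuation from the flat limits of the powers of $\fm_y$. Set $J_i:=\fm_y^i\cap(T\otimes k[[\sigma]])$, and let $I_i\subseteq T$ be its reduction modulo $\sigma$. The quotient of $T\otimes k[[\sigma]]$ by $J_i$ is torsion free, and it is finite over $k[[\sigma]]$ because $J_1^i\subseteq J_i$. Hence
\[
\dim_kT/I_i=\binom{i+n}{n+1}.
\]
In particular, $\fm:=I_1$ is a maximal ideal. We have $I_iI_{i'}\subseteq I_{i+i'}$, so $F(f):=\sup\{i\mid f\in I_i\}$ is a filtration.

This filtration has level $n+1$. Indeed, $\psi\in\Psi$ extends to a map
\[
T\otimes k[[\sigma]]\to T\otimes k[[\sigma^{1/q}]],\qquad f\otimes g\mapsto\psi(f)\otimes g^{1/q}.
\]
By \eqref{eq:pigeon} at the smooth point $y$, it sends $J_i$ into the extension of $J_{i'}$, where $qi'\geq i-(n+1)(q-1)$. Reducing modulo $\sigma^{1/q}$ gives $\psi(I_i)\subseteq I_{i'}$.

Let $0\neq c\in T$. If $c^m\in I_i$, then
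\[
\binom{i+n}{n+1}\leq\dim_kT/(c^m,\fm^i)\leq m\dim_kT/(c,\fm^i)=m\cdot O(i^n),
\]
so $F(c^m)/m$ is bounded. Lemma \ref{lem:valuation} now gives a valuation $u\geq F$, and $A_{X,\Delta}(u|_K)\leq n+1$ by Lemma \ref{lem:cone}. By the same lemma and Proposition \ref{prop:sections}(1), each of our $N+1$ bases contains an element $f_m$ with $u(f_mt^m)<l$. Thus
\begin{equation}\label{eq:survive}
f_mt^m\notin I_l.
\end{equation}

The corresponding $N+1$ columns of $\mathcal W$ are linearly dependent. By Cramer's rule, they satisfy a non-trivial relation whose non-zero coefficients $w_m$ are minors up to sign. This relation says that
\[
\sum_m f_mt^m\otimes\gamma(w_mt^{-m})\in\fm_y^l.
\]
Divide by the power of $\sigma$ which makes the smallest order of a coefficient zero, and reduce modulo $\sigma$. We get a non-trivial linear combination of the $f_mt^m$ which lies in $I_l$. By \eqref{eq:survive}, it has at least two terms, say in degrees $m>m'$. Then \eqref{eq:arc} gives
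\[
\ord_E(w_m)-m\ord_E(L)=\ord_E(w_{m'})-m'\ord_E(L).\qedhere
\]
\end{proof}

\section{A bounded alteration}\label{sec:alteration}

Until the end of Section \ref{sec:semiample}, we fix a sequence $(X_j,\Delta_j,L_j)$ over fields $k_j$ which satisfies the assumptions of Theorem \ref{thm:main} for the same $p$, $n$, and $a$. We write $K_j:=k_j(X_j)$ and let $k$ be the ultraproduct of the $k_j$.

Replacing $L_j$ by a linearly equivalent divisor, we may assume that $L_j=D_j-D_j'$ with $D_j\in|(m_1+1)L_j|$ and $D_j'\in|m_1L_j|$. Make the choices of the last two sections for each $j$. The constant function $1$, the sections $s_i$, and the bases defining $\mathcal W$ all lie in $H^0(mD_j)$, for some $m>m_1+m_2$ independent of $j$. The system $|mD_j|$ maps $X_j$ birationally onto a variety $W_j$ of bounded degree in a projective space of bounded dimension.

By Subsection \ref{ss:ultra}, the $W_j$ come from a projective variety $W$ over $k$. From now on $K$ denotes $k(W)$. The functions listed above are ratios of linear forms, so they come from elements of $K$. The map given by $x_1,\dots,x_n$ is generically \'etale, and Taylor coefficients commute with base change. Hence the matrices $\mathcal W$ come from a matrix over $K$. Set $r:=N!$. By Proposition \ref{prop:wronskian}, there is a finite set $\mathcal H\subseteq K^\times$ such that, for almost all $j$,
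\begin{equation}\label{eq:finite}
v(rL_j)\in\{v(h_j)\mid h\in\mathcal H\}\qquad\text{for all divisorial valuations $v$ of $K_j$}.
\end{equation}

Choose a projective model of $K$ on which all ratios of elements of $\mathcal H$ define morphisms to $\mathbb P^1$. By \cite[Theorem 7.3]{dJ}, it admits a smooth projective alteration $Y$, with an action of a finite group $G$, such that $k(Y)^G$ is purely inseparable over $K$ and the divisors of all $h\in\mathcal H$ are supported on a simple normal crossing divisor $\Sigma\subseteq Y$.

\begin{proposition}\label{prop:morphism}
There is a nef and big $G$-invariant divisor $M$ on $Y$ such that, for almost all $j$, the rational map $\pi_j\colon Y_j\dashrightarrow X_j$ is a morphism and $\pi_j^*(rL_j)=M_j$.
\end{proposition}

\begin{proof}
Fix a closed point $y\in Y_j$ and local parameters $z_1,\dots,z_n$ such that the components of $\Sigma_j$ through $y$ are coordinate hyperplanes. For $\xi\in\R^n_{\geq0}$, let $v_\xi$ be the monomial valuation with weights $\xi$. The function $\lambda(\xi):=v_\xi(rL_j)$ is continuous, and the functions $\ell_h(\xi):=v_\xi(h_j)$ are linear. By \eqref{eq:finite}, $\lambda(\xi)$ is one of the numbers $\ell_h(\xi)$ when $\xi$ is rational, and hence for all $\xi$.

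For $h,h'\in\mathcal H$, one of $h_j/h_j'$ and $h_j'/h_j$ is regular at $y$. So $\ell_h-\ell_{h'}$ is either zero or nowhere zero on $\R^n_{>0}$. By connectedness, $\lambda=\ell_h$ for a single $h$.

Choose $i$ such that $irL_j$ is Cartier and very ample. Let $\mathfrak b$ be the fractional ideal of $\OO_{Y_j,y}$ generated by $h_j^iH^0(irL_j)$. Then $v_\xi(\mathfrak b)=i(\ell_h(\xi)-\lambda(\xi))=0$ for all $\xi$. In particular, $\mathfrak b$ has order zero along the components of $\Sigma_j$ through $y$. By \eqref{eq:finite}, it has order zero along all other prime divisors through $y$ as well. Thus $\mathfrak b$ is an ideal, and taking $\xi=(1,\dots,1)$ shows that it is the unit ideal. Hence $\pi_j$ is a morphism at $y$.

By \eqref{eq:finite}, the divisor $\pi_j^*(rL_j)$ is supported on $\Sigma_j$ and its coefficients lie in a fixed finite set of integers. So it comes from a divisor $M$ on $Y$. As $M_j$ is nef, big, and $G$-invariant for almost all $j$, so is $M$.
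\end{proof}

\section{Fibres over the cone}

Define
\[
P:=\Spec_Y\bigoplus_{m\in\Z}\OO_Y(mM)\,t^m,\qquad Q_j:=\Spec_{X_j}\bigoplus_{m\in\Z}\OO_{X_j}(mrL_j)\,t^m.
\]
Then $P$ is a $\Gm$-torsor over $Y$ with an action of $G$, and $Q_j$ is a normal quasi-affine variety. There are $\Gm$-equivariant surjective morphisms
\[
\rho_j\colon P_j\to Q_j.
\]
They are proper, because $P_j\to Q_j\times_{X_j}Y_j$ is finite. We compactify $P$ to $\overline P:=\mathbb P_Y(\OO(M)\oplus\OO(2M))$, and fix a projective embedding of $\overline P$. In this section we bound the degrees of the fibres of $\rho_j$. The constants $c_2,c_3,c_4$ may depend on the sequence, but not on $j$.

\begin{lemma}\label{lem:izumi}
There is an integer $c_4$ such that, for almost all $j$, any two closed points $y,y'\in P_j$ with the same image $x\in Q_j$ satisfy
\[
\ord_y(g)\leq c_4\ord_{y'}(g)\qquad\text{for all } g\in\OO_{Q_j,x}.
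\]
\end{lemma}

\begin{proof}
Set $R:=\OO_{Q_j,x}$, and let $v$ and $v'$ be the restrictions of $\ord_y$ and $\ord_{y'}$ to $K_j(t)$. The ring $R$ is a localisation of the ring $T$ of Subsection \ref{ss:cones} for the divisor $rL_j$. We use the form $\eta=\omega\wedge\dlog t$ and the set $\Psi$ defined there.

\emph{Step 1. There is $c_2$ such that $A_\psi(v),A_\psi(v')\leq c_2$ for all $\psi\in\Psi$.}

The map $f\mapsto\phi_\eta(f)^p$ is defined on the separable closure $K'$ of $K(t)$ in $k(P)$. Extend it to a $(K')^p$-linear endomorphism $\mathcal D$ of $k(P)$. Then $\mathcal D$ is $k(P)^{q_0}$-linear for some power $q_0$ of $p$. Cover $P$ by finitely many affine open sets, on each of which $g_0\mathcal D$ preserves regular functions for some non-zero regular function $g_0$.

These data specialise to $P_j$. The orders of the specialisations of $g_0$ at closed points are bounded independently of $j$. So \eqref{eq:pigeon} shows that $\mathcal D_j$ lowers $\ord_y$ by at most a constant independent of $j$ and $y$. On $K_j(t)$, the map $\mathcal D_j$ is again $f\mapsto\phi_\eta(f)^p$, since both are $K_j(t)^{q_0}$-linear and they agree on a basis of monomials in $x_1,\dots,x_n,t$. Thus $A_\eta(v)$ is bounded.

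If $\psi=\phi_\eta^e(\theta\,\cdot\,)\in\Psi$, then $\Div\theta\geq-(q-1)\Theta_j$ near the centre of $v$ on $X_j$. So $A_\psi(v)\leq A_\eta(v)+v(\Theta_j)$ by \eqref{eq:twist}. The last term is a multiplicity of the effective $\Q$-divisor $\pi_j^*\Theta_j\sim_\Q\frac{(n+1)m_1}{r}M_j$, whose degree is bounded. The same argument applies to $v'$.

\emph{Step 2. We construct a valuation from $v$ and $v'$.}

For $f\in R$, set
\[
F(f):=\sup\Big\{\min_i\big(v(f_i)+v'(f_i)\big)\ \Big|\ f=\sum_if_i,\ f_i\in R\Big\}.
\]
This is a filtration of level $2c_2$. Both $v$ and $v'$ are divisorial and centred at the closed point of the excellent normal local ring $R$. By Izumi's theorem (\cite{Ree,HS}), $v'\leq cv$ on $R$ for some $c$, which may depend on $j$, $y$, and $y'$. Hence $F\leq(1+c)v$. By Lemmas \ref{lem:valuation} and \ref{lem:cone}, there is a valuation $u\geq F$ whose restriction $u_0$ to $K_j$ satisfies
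\[
A_{X_j,\Delta_j}(u_0)\leq A_\eta(u)-u_0(K_{X_j}+\Delta_j)\leq2c_2.
\]
As $aL_j-(K_{X_j}+\Delta_j)$ is big, the effective divisor $K_{X_j}+\Delta_j+\Theta_j$ is bounded above by an effective divisor which is $\Q$-linearly equivalent to $(a+(n+1)m_1)L_j$. So Corollary \ref{cor:alpha} bounds $u_0(K_{X_j}+\Delta_j)$, and therefore $A_\eta(u)$, from above.

Fix $m\in\{2m_1,2m_1+1\}$ prime to $p$, and $0\neq s\in H^0((mr-m_1)L_j)$. Set $w_i:=ss_it^m\in R$ for $0\leq i\leq n$. Then $\dlog w_0\wedge\dots\wedge\dlog w_n=\pm m\eta$, so the $w_i$ form a $p$-basis of $K_j(t)$. The numbers $u(w_i)\geq0$ are bounded, by Lemma \ref{lem:cone} and Corollary \ref{cor:alpha}.

Let $V_q\subseteq R$ be the space of polynomials in the $w_i$ of degree less than $q$ in each variable. It has dimension $q^{n+1}$. By \eqref{eq:orthogonal}, there is a positive integer $c_3$ such that
\begin{equation}\label{eq:upper}
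F(f)\leq u(f)\leq c_3q\qquad\text{for all $q$ and all } 0\neq f\in V_q.
\end{equation}

\emph{Step 3. The lemma holds with $c_4:=(5c_3)^{n+1}$.}

Suppose that $0\neq g\in R$ satisfies $v(g)>c_4v'(g)$. For $q\gg0$, let $h$ be the smallest power of $g$ with $v(h)\geq2c_3q$. Then $c_4v'(h)<v(h)\leq3c_3q$. Consider the sums $\sum_{i=0}^{c_4}f_ih^i$ with $f_i\in V_q$. There are $(c_4+1)q^{n+1}$ parameters, while vanishing to order $5c_3q$ at the smooth point $y'$ imposes at most $c_4q^{n+1}$ linear conditions. So we can choose $f_i$, not all zero, such that $v'(\sum f_ih^i)\geq5c_3q$.

Let $i$ be the smallest index with $f_i\neq0$. Dividing the sum by $h^i$, we obtain
\[
v'(f_i+hf')\geq2c_3q\qquad\text{for some } f'\in R.
\]
Since $v(hf')\geq2c_3q$, the decomposition $f_i=(f_i+hf')-hf'$ shows that $F(f_i)\geq2c_3q$. This contradicts \eqref{eq:upper}.
\end{proof}

The next lemma produces functions which violate such an inequality. For a curve $C\subseteq P$, we write $\ord_C$ for the multiplicity at its generic point.

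\begin{lemma}\label{lem:fujita}
Let $y\in P$ be a closed point, let $C_1,\dots,C_h\subseteq P$ be closed irreducible curves which are not complete, and let $c>0$. Then there is a non-zero regular function $f$ on $P$ with $\ord_y(f)>c\cdot\ord_{C_i}(f)$ for all $i$.
\end{lemma}

\begin{proof}
The tautological divisor $B$ on $\overline P$ is nef and big, and its restriction to $P$ is trivial. Each of the two components of $\overline P\setminus P$ becomes linearly equivalent to $B$ after adding the pullback of $M$ or $2M$. The closure $\overline C_i$ meets one of these components, so $B\cdot\overline C_i>0$.

By Fujita's vanishing theorem \cite{Fuj83}, there is an ample divisor $A$ such that
\[
H^0(\overline P,A+mB)\to H^0\big(\overline C_i,(A+mB)|_{\overline C_i}\big)
\]
is surjective for all $i$ and all $m\geq0$. Choose a non-zero section $s$ of some $m'B-A$, and an integer $l'>\max_i\ord_{C_i}(s)$. Multiplying by $s$, we see that the subspace $\{\ord_{C_i}\geq l'\}$ of $H^0((m+m')B)$ has codimension at least $h^0((A+mB)|_{\overline C_i})$. This tends to infinity with $m$. On the other hand, the subspace $\{\ord_y\geq cl'\}$ has bounded codimension. For $m\gg0$, a general element of the latter has order less than $l'$ along every $C_i$.
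\end{proof}

\begin{proposition}\label{prop:fibres}
There is an integer $b$ such that, for almost all $j$, all closed fibres of $\rho_j$ have degree at most $b$ as subsets of $\overline P_j$.
\end{proposition}

\begin{proof}
For each $j$, choose a closed fibre $\Phi_j$ of maximal degree. Let $\Phi\subseteq P(k)$ be the ultraproduct of the sets $\Phi_j(k_j)$, and let $Z\subseteq P$ be its Zariski closure. We have $\Phi_j\subseteq Z_j$ for almost all $j$, since otherwise we could choose a point of $\Phi$ outside $Z$.

Suppose first that $Z$ is complete. Every irreducible component of $Z$ contains a point of $\Phi$. So every irreducible component of $Z_j$ meets $\Phi_j$, and it is contracted by $\rho_j$ because $Q_j$ is quasi-affine. Thus $\Phi_j=Z_j$ for almost all $j$, and we are done.

Otherwise, $Z$ contains a closed irreducible curve $C$ which is not complete. Fix $y=(y_j)\in\Phi$. By Lemma \ref{lem:fujita}, there is a non-zero regular function $f$ on $P$ with
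\[
\ord_y(f)>c_4|G|\cdot\ord_{\sigma C}(f)\qquad\text{for all }\sigma\in G.
\]
For a suitable $q$, the function $g:=(\prod_{\sigma\in G}\sigma^*f)^q$ lies in $K(t)$. It satisfies $\ord_y(g)>c_4\ord_C(g)$. The points at which $g$ has order at most $\ord_C(g)$ form an open set which meets $Z$. Hence this set contains a point $y'=(y_j')\in\Phi$, and
\[
\ord_{y_j}(g_j)>c_4\ord_{y_j'}(g_j)\qquad\text{for almost all } j.
\]
The function $g_j\in K_j(t)$ is regular on $P_j$, and so also on the normal variety $Q_j$. As $y_j$ and $y_j'$ lie in the same fibre, this contradicts Lemma \ref{lem:izumi}.
\end{proof}

\section{Semiampleness in the limit}\label{sec:semiample}

Almost all the divisors $M_j$ are semiample. We use Proposition \ref{prop:fibres} to show that $M$ is semiample as well. For a reduced closed subscheme $V\subseteq Y$, write $P_V:=P\times_YV$. Sections of $mM|_V$ are the same as homogeneous functions of degree $m$ on $P_V$.

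\begin{lemma}\label{lem:relation}
There is a closed subset $\mathcal R\subseteq P\times P$ with the following properties.
\begin{enumerate}
\item It is a $\Gm$-invariant equivalence relation, and it is proper over $P$.
\item Every connected complete subset of $P$ lies in an equivalence class.
\item Let $V\subseteq Y$ be a subvariety of positive dimension on which $M$ is not big, and let $H\subseteq Y$ be an effective ample divisor. Then every closed point of $P_V$ is equivalent to a point of $P_{V\cap H}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal R$ consist of the pairs of points which lie on a connected closed subset of $\overline P$ that is contained in $P$ and cut out by forms of degree $b$. This set is constructible, and $\mathcal R_j$ has the same description. By Proposition \ref{prop:fibres}, and since $Q_j$ is quasi-affine, the classes of $\mathcal R_j$ are the connected components of the fibres of $\rho_j$. These are the fibres of the Stein factorisation of $\rho_j$. So (1) and (2) hold for almost all $\mathcal R_j$, and hence for $\mathcal R$.

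It is also enough to check (3) for almost all $j$. The map $\pi_j|_{V_j}$ is not generically finite. So a closed point $y\in(P_V)_j$ lies over an irreducible curve $C\subseteq V_j$ contracted by $\pi_j$. The preimage of $C$ in $P_j$ is an irreducible surface, which $\rho_j$ maps to a single orbit. It therefore contains a complete irreducible curve through $y$. This curve surjects onto $C$, and $C$ meets $H_j$.
\end{proof}

We need two results specific to positive characteristic.
\begin{itemize}
\item A nef line bundle on a projective scheme over $k$ is semiample if its restriction to its exceptional locus is semiample (\cite[Theorem 0.2]{Kee99}). The exceptional locus is the reduced closure of the union of the positive-dimensional subvarieties on which the bundle is not big.
\item A finite set-theoretic equivalence relation on a scheme of finite type over $k$ has a geometric quotient, and the quotient map is finite (\cite[Theorem 6]{Kol}). If the scheme is $\Spec S$, then the quotient is affine by Chevalley's theorem. So $S$ is finite over its subring of invariant functions.
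\end{itemize}

\begin{proposition}\label{prop:semiample}
The divisor $M$ is semiample.
\end{proposition}

\begin{proof}
Call a function on $P_V$ \emph{invariant} if it takes equal values at equivalent closed points of $P_V$. We prove the following by Noetherian induction on the reduced closed subscheme $V\subseteq Y$: \emph{for some $m>0$, the invariant sections of $mM|_V$ have no common zero.}

First, we show that $M|_V$ is semiample. If its exceptional locus is not $V$, this follows from Keel's theorem and induction. Otherwise, by Kodaira's lemma, every irreducible component of $V$ has positive dimension and $M$ is not big on it. Choose an effective ample divisor $H$ containing no component of $V$. Let $f$ be an invariant section of $mM|_{V\cap H}$. By Lemma \ref{lem:relation}(3), it extends uniquely to an invariant map of sets $\tilde f\colon P_V(k)\to k$, which is homogeneous of degree $m$. The graph of $\tilde f$ is the image of
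\[
\mathcal R\cap(P_V\times P_{V\cap H})\to P_V\times\mathbb A^1,\qquad(y,y')\mapsto(y,f(y')).
\]
So the graph is closed, and its projection to $P_V$ is proper and bijective. This projection is thus a finite universal homeomorphism, and a power of Frobenius factors through it. Hence $\tilde f^q$ is a section of $qmM|_V$ for $q\gg0$. By induction, we can choose finitely many $f$ of the same degree without a common zero. Then the sections $\tilde f^q$ have no common zero either.

It remains to find invariant sections. As $M|_V$ is semiample, the ring
\[
S:=k\oplus\bigoplus_{m>0}H^0(V,mM|_V)
\]
is finitely generated. Let $o\in\Spec S$ be the vertex. The natural map $\rho\colon P_V\to\Spec S\setminus\{o\}$ is proper and surjective with connected fibres. By Lemma \ref{lem:relation}(2), each fibre lies in an equivalence class. Therefore
\[
\mathcal R':=(\rho\times\rho)\big(\mathcal R\cap(P_V\times P_V)\big)\cup\{(o,o)\}
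\]
is a $\Gm$-invariant equivalence relation on $\Spec S$.

The quotient of $\mathcal R\cap(P_V\times P_V)$ by $\Gm$ is proper over $V$. So its image in $\Proj(S\otimes S)$ is closed, and $\mathcal R'$ is the cone over this image. The fibres of the two projections $\mathcal R'\to\Spec S$ over $o$ consist of the single point $(o,o)$. By the graded Nakayama lemma, these projections are finite.

By Koll\'ar's theorem, $S$ is finite over the subring of $\mathcal R'$-invariant functions. This subring is graded, so its homogeneous elements of positive degree have no common zero other than $o$. Taking powers of finitely many of them completes the induction.
\end{proof}

\section{Boundedness}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The bound on $L^n$ follows from \eqref{eq:mult}. Suppose that no $m$ as in the theorem exists. Then there is a sequence $(X_j,\Delta_j,L_j)$ such that $j!\,L_j$ is not a very ample Cartier divisor. We apply the constructions of Section \ref{sec:alteration} to it. By Proposition \ref{prop:semiample}, there is $m'>0$ such that $|m'M_j|$ is free for almost all $j$.

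Let $x\in X_j$ be a closed point. A positive multiple of $M_j$ is trivial on $\pi_j^{-1}(x)$. So a general $D\in|m'M_j|$ is disjoint from this fibre, and the effective divisor
\[
(\pi_j)_*D\sim m'r\,[k(Y):K]\,L_j
\]
does not contain $x$. Thus a fixed multiple of $L_j$ is Cartier and free for almost all $j$.

By Proposition \ref{prop:sections}(2), a further fixed multiple defines a finite birational morphism $X_j\to X_j'$ onto a variety of bounded degree. The $X_j'$ come from a projective variety $X'$ over $k$. The normalisation of $X'$ specialises to that of $X_j'$, which is $X_j$. Some power of $\OO(1)$ is very ample on the normalisation of $X'$. Hence a fixed multiple of $L_j$ is Cartier and very ample for almost all $j$. This contradicts the choice of the sequence.

Finally, $aL-(K_X+\Delta)$ is big and $K_X+\Theta\geq0$, so
\[
\Delta\cdot L^{n-1}\leq\big(a+(n+1)m_1\big)L^n.
\]
If the non-zero coefficients of $\Delta$ are at least $\frac1a$, this bounds the degree of $\Supp\Delta$.
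\end{proof}

\subsection{The proofs of Corollary \ref{cor:fano} and Theorem \ref{thm:kss}}

\begin{proof}[Proof of Corollary \ref{cor:fano}]
Apply Theorem \ref{thm:main} to $L:=-a(K_X+\Delta)$, with $a^2$ in place of $a$. The pairs are bounded, and $H:=-m(K_X+\Delta)$ is Cartier and very ample for some $m=m(p,n,a)$. The number $H^n$ is a bounded positive integer, so there are finitely many volumes.

Let $D_1,\dots,D_d\in|H|$ be general, where $d:=na+1$, and set $\Delta^c:=\Delta+\frac1{md}\sum_iD_i$. Then $md(K_X+\Delta^c)\sim0$. The centre of a prime divisor $E$ over $X$ lies in at most $n$ of the $D_i$. Hence
\[
\ord_E(\Delta^c-\Delta)\leq\frac{na}{d}A_{X,\Delta}(E)<A_{X,\Delta}(E),
\]
and $(X,\Delta^c)$ is klt.
\end{proof}

A klt Fano variety $X$ of dimension $n$ is \emph{K-semistable} if
\[
A_X(E)\geq\frac{1}{(-K_X)^n}\int_0^\infty\vol(-K_X-sE)\,ds
\]
for every prime divisor $E$ over $X$.

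\begin{proof}[Proof of Theorem \ref{thm:kss}]
We recall the standard bound on the $\alpha$-invariant (\cite{FO}). Let $0\leq D\sim_\Q-K_X$, and let $E$ be a prime divisor over $X$ with $\mu:=\ord_E(D)>0$. Adding $\frac s\mu D$ to divisors in the class of $-(1-\frac s\mu)K_X$ shows that
\[
\vol(-K_X-sE)\geq\Big(1-\frac s\mu\Big)^n(-K_X)^n\qquad\text{for } 0\leq s\leq\mu.
\]
So K-semistability gives $A_X(E)\geq\mu/(n+1)$. Thus $\alpha(X;-K_X)\geq\frac1{n+1}$, and Corollary \ref{cor:fano} applies with any integer $a\geq\max(n+1,1/V)$.
\end{proof}

\end{document}
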